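\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{microtype}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{problem}{Descent Problem}
\newtheorem*{maintheorem}{Descent Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{setup}[theorem]{Setup}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
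\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\red}{\mathrm{red}}

\title[Flat descent of toric singularities]{Flat descent of toric, spherical and weighted homogeneous singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f:X\to Y$ be a flat morphism of complex varieties, with no equivariance assumed.
We prove that if $X$ is formally toric, spherical or weighted homogeneous at $x$, then so is $Y$ at $f(x)$.
The same holds for subschemes and their preimages, and for torus actions of any complexity.
We also show that a subscheme of $\mathbf P^n$ has a torus of symmetries at least as large as that of its preimage in any normal finite cover.
\end{abstract}

\maketitle

\noindent\textbf{Scope.}
The goal behind this paper was to decide whether a finite surjection onto a smooth simply connected projective variety can lower the rank of the automorphism group.
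That question is not settled here.
We prove the local statement for all flat morphisms, and the global statement for subschemes of $\mathbf P^n$.
In codimension at least two our preimages are scheme-theoretic, so the results do not contain the linearity theorem of \cite{LM26}.

\section{Introduction}
\label{sec:introduction}

The ground field is $\mathbb C$.
A \emph{local algebra} is a complete Noetherian local $\mathbb C$-algebra $(R,\fm)$ with residue field $\mathbb C$.
A \emph{marking} of $R$ is a finite, possibly empty, list of ideals $\fa=(\fa_i)$.
An \emph{action} of a linear algebraic group on $(R,\fa)$ is an action by algebra automorphisms that preserves every $\fa_i$ and is rational on every $R/\fm^j$.
When $R_\red$ is a domain, the \emph{complexity} is
\[
 c(R,\fa)=\dim R-\max_T\dim T,
\]
where $T$ runs over the tori that act on $(R,\fa)$ with finite kernel on $R_\red$.
We call $(R,\fa)$
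\begin{itemize}
\item \emph{weighted homogeneous} if $\Gm$ acts on it with positive weights on $\fm/\fm^2$;
\item \emph{toric} if $R$ is normal and $c(R,\fa)=0$;
\item \emph{spherical} if $R$ is normal and a connected reductive group acts on $(R,\fa)$ so that $\gr_\fm R$ is multiplicity free.
\end{itemize}
The second condition is the usual notion of a toric singularity with monomial ideals; see Remark~\ref{rem:toric}.

\begin{problem}
Let $R\to S$ be a flat local homomorphism.
If $(S,\fa S)$ has a large group of symmetries, must $(R,\fa)$ have one too?
\end{problem}

The given action usually does not descend.
For example, the diagonal torus of $\mathbb C^2$ does not permute the fibers of $(x,y)\mapsto(x+y,xy)$.
An action on the target therefore has to be constructed.

The problem belongs to a line of results saying that pull-back cannot simplify a singularity.

In dynamics, Luo--Meng proved that an irreducible subvariety of $\mathbf P^n$ which is totally invariant under an endomorphism of degree greater than one is linear \cite{LM26}.
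Matsuzawa--Yoshikawa then showed that the components of a totally invariant closed set are coordinate subspaces for a single choice of coordinates \cite{MY26}.
Thus such a set is stable under a maximal torus, although the endomorphism need not be compatible with any torus.
The present paper looks for tori of this kind without using iteration.

In local analytic geometry, Ebenfelt--Rothschild asked whether a germ is smooth when its reduced preimage under a finite map of smooth germs is smooth \cite{ER07}.
Lebl proved that normality descends in this setting \cite{Leb08}.
Giraldo--Roeder answered the question for hypersurfaces \cite{GR20}, and Nowak for geometric complete intersections \cite{Now23}.
Xu has recently shown that a normal finite image of a smooth germ is a quotient singularity \cite{Xu26}; see also \cite{Loc26}.

In commutative algebra, regularity, normality and the Cohen--Macaulay and Gorenstein properties descend along flat local homomorphisms \cite[Section~23]{Mat86}, as does the complete intersection property \cite{Avr75}.
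All of these have homological criteria, whereas the properties defined above assert the existence of a group action.
The passage from derivations to such actions goes back to Saito \cite{Sai71} and Scheja--Wiebe \cite{SW73}.
For reductive groups it was developed by M\"uller and Hauser--M\"uller \cite{Mul86,HM89}.

The projective counterpart begins with Lazarsfeld's theorem that a smooth finite image of $\mathbf P^n$ is $\mathbf P^n$ \cite{Laz84}.
Occhetta--Wi\'sniewski extended it to toric sources and targets of Picard number one \cite{OW02}.

Our main result answers the Descent Problem.
The homomorphism need not be finite, and nothing is assumed about its fibers.

\begin{maintheorem}
Let $R\to S$ be a flat local homomorphism of local algebras, and let $\fa$ be a marking of $R$.
\begin{enumerate}
\item If $(S,\fa S)$ is weighted homogeneous, then so is $(R,\fa)$.
\item If $S_\red$ is a domain, then $c(R,\fa)\leq c(S,\fa S)$.
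\item If $(S,\fa S)$ is toric, respectively spherical, then so is $(R,\fa)$.
\end{enumerate}
\end{maintheorem}

For instance, an ideal of $\mathbb C[[y_1,\ldots,y_m]]$ that becomes monomial after a regular sequence is substituted for the variables is already monomial in suitable coordinates.
For divisors, only the support of the preimage matters.
When the source is smooth, Xu's theorem also lets us replace flatness by a condition on dimensions.

\begin{corollary}\label{cor:divisors}
Let $f:(\mathbb C^n,0)\to(Y,y)$ be a holomorphic germ, where $Y$ is normal of dimension $m$ and $\dim f^{-1}(y)=n-m$.
Write $Y=\mathbb C^m/\Gamma$ with $\Gamma$ finite and without reflections, as is possible by \cite{Xu26}.
Let $D\subset Y$ be a reduced Weil divisor.
If $f^{-1}(D)_\red$ has normal crossings, respectively is weighted homogeneous, then the same holds in suitable formal coordinates for the reduced preimage of $D$ in $\mathbb C^m$.
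\end{corollary}

\begin{corollary}\label{cor:bundles}
Let $f:\mathbf P^n\to\mathbf P^n$ be a surjective endomorphism and $\mathcal V$ a vector bundle.
If $f^*\mathcal V$ is equivariant for some maximal torus of $\PGL_{n+1}$, then so is $\mathcal V$.
\end{corollary}

Over $\mathbf P^n$, a vanishing theorem can take the place of flatness of the map of cones.
This gives a global statement for an arbitrary normal source.

\begin{theorem}\label{thm:projective}
Let $X$ be a normal projective variety with a faithful action of a torus $T$, and let $f:X\to\mathbf P^n$ be finite and surjective.
Let $V_1,\ldots,V_m\subseteq\mathbf P^n$ be closed subschemes whose scheme-theoretic preimages are $T$-stable.
Then a torus of dimension $\dim T$ in $\PGL_{n+1}$ preserves every $V_i$.
\end{theorem}

As an example, let $h\neq0$ be a form on $\mathbf P^n$ and let $[f_0:\cdots:f_n]$ be a surjective endomorphism.
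If the Newton polytope of $h(f_0,\ldots,f_n)$ has dimension $k$, then that of $h$ has dimension at most $k$ after a linear change of variables.

\begin{remark}\label{rem:sharp}
Flatness cannot be omitted from the Descent Theorem, since $\mathbb C^2/\Gamma$ is not toric when $\Gamma\subset\mathrm{SL}_2$ is finite and nonabelian.
The converse implications fail, since every Cohen--Macaulay local algebra is finite and flat over a regular one.
\end{remark}

The proof removes the directions in which $(R,\fa)$ is a product and then transfers the group to what remains.

\begin{setup}\label{setup:standing}
Let $(R,\fm)\to(S,\fn)$ and $\fa$ be as in the Descent Theorem.
We fix these objects.
\begin{itemize}
\item A decomposition $R=R_0[[t_1,\ldots,t_k]]$, $\fa=\fa^0R$, given by Lemma~\ref{lem:splitting}.
Every derivation of $R_0$ that preserves the ideals in $\fa^0$ also preserves the maximal ideal $\fm_0$.
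\item The vector spaces $E_j=\fm_0^jS/\fn\fm_0^jS$ for $j\geq0$.
\end{itemize}
The composite $R_0\to S$ is flat and local.
Hence
\begin{equation}\label{eq:graded}
 \gr_{\fm_0}R_0\xrightarrow{\ \sim\ }\bigoplus_{j\geq0}E_j
\end{equation}
is an isomorphism of graded algebras, and by \cite[Theorem~15.1]{Mat86}
\begin{equation}\label{eq:dimension}
 \dim S/\fm_0S=\dim S-\dim R_0.
\end{equation}
By the Artin--Rees lemma, for every $J$ and all sufficiently large $L$, the spaces $E_0,\ldots,E_J$ are distinct graded pieces of the filtration of $S/\fn^L$ induced by
\begin{equation}\label{eq:chain}
 S\supseteq\fn\supseteq\fm_0S\supseteq\fn\fm_0S\supseteq\fm_0^2S\supseteq\cdots.
\end{equation}
An action of a group $G$ on $(R_0,\fa^0)$ extends to an action of $G\times\Gm^k$ on $(R,\fa)$, where $G$ fixes the $t_i$ and $\Gm^k$ rescales them.
\end{setup}

\begin{proof}[Proof of the Descent Theorem]
Let a connected reductive group $G$ act on $(S,\fa S)$.
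By Lemma~\ref{lem:action}, the ideal $\fm_0S$ is $G$-stable, and $G$ acts on $(R_0,\fa^0)$ so that \eqref{eq:graded} is equivariant.

For (1), take $G=\Gm$ with positive weights on $\fn/\fn^2$.
The space $E_1\simeq\fm_0/\fm_0^2$ is a subquotient of $\fn/\fn^L$, so its weights are positive.
It remains to give each $t_i$ weight one.

For (2), note that $R\to S$ is injective, so $R_\red$ is a domain.
Put $\overline S=S_\red$.
Take for $G$ a torus $T$ that acts with finite kernel on $\overline S$ and has dimension $\dim S-c(S,\fa S)$.
Let $T_0$ be the identity component of the kernel of its action on $(R_0)_\red$.
The equivariant surjection
\[
 \fm_0/\fm_0^2\longrightarrow\fm_0\overline S/\fn\fm_0\overline S
\]
factors through the cotangent space of $(R_0)_\red$, so $T_0$ acts trivially on its target.
By complete reducibility and Nakayama's lemma, $\fm_0\overline S$ is generated by $T_0$-invariant elements.
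Lemma~\ref{lem:invariants} and \eqref{eq:dimension} give
\[
 \dim T_0\leq\dim S-\dim R_0.
\]
Choose a subtorus $T_1\subseteq T$ complementary to $T_0$.
Then $T_1\times\Gm^k$ acts on $(R,\fa)$ with finite kernel on $R_\red$.
Therefore
\[
 c(R,\fa)\leq\dim R_0-\dim T+\dim T_0\leq\dim S-\dim T=c(S,\fa S).
\]

For (3), the ring $R$ is normal by faithfully flat descent.
The toric case now follows from (2).
In the spherical case, choose $G$ so that $\gr_\fn S$ is multiplicity free.
Then every $S/\fn^L$ is multiplicity free, and \eqref{eq:chain} shows that $\bigoplus_jE_j\simeq\gr_{\fm_0}R_0$ is as well.
Thus $\gr_\fm R=(\gr_{\fm_0}R_0)[t_1,\ldots,t_k]$ is multiplicity free for $G\times\Gm^k$.
\end{proof}

\section{Vector fields along a flat morphism}
\label{sec:fields}

Write $\Der(R,\fa)$ for the $R$-module of $\mathbb C$-derivations $\delta$ of $R$ such that $\delta(\fa_i)\subseteq\fa_i$ for all $i$.
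Every derivation is continuous, because it maps $\fm^{j+1}$ into $\fm^j$.

The decomposition in Setup~\ref{setup:standing} comes from the Nagata--Zariski--Lipman lemma \cite[Theorem~30.1]{Mat86}.
We recall the argument in order to keep track of the marking.

\begin{lemma}\label{lem:splitting}
Let $(R,\fa)$ be a marked local algebra.
There is a marked local algebra $(R_0,\fa^0)$ such that $R=R_0[[t_1,\ldots,t_k]]$, $\fa_i=\fa_i^0R$ for all $i$, and every element of $\Der(R_0,\fa^0)$ preserves the maximal ideal of $R_0$.
\end{lemma}

\begin{proof}
If every element of $\Der(R,\fa)$ preserves $\fm$, take $R_0=R$.
Otherwise there are $\delta\in\Der(R,\fa)$ and $t\in\fm$ with $\delta(t)$ a unit.
After rescaling $\delta$, assume that $\delta(t)=1$.
The formula
\[
 \pi(a)=\sum_{j\geq0}\frac{(-t)^j}{j!}\delta^j(a)
\]
defines a continuous algebra endomorphism of $R$ with $\delta\pi=0$, $\pi(t)=0$ and $\pi(a)\equiv a\pmod t$.
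Its image $R'=\ker\delta$ is therefore isomorphic to $R/tR$.
By the binomial theorem,
\begin{equation}\label{eq:taylor}
 a=\sum_{j\geq0}\frac{\pi(\delta^ja)}{j!}\,t^j\qquad(a\in R).
\end{equation}
An expansion $\sum_ja_jt^j$ with $a_j\in R'$ is unique, since $\pi\delta^j$ sends it to $j!\,a_j$.
Hence $R=R'[[t]]$.

Ideals of $R$ are closed.
Thus for $a\in\fa_i$, all coefficients in \eqref{eq:taylor} lie in $\fa_i\cap R'$, and $\fa_i=(\fa_i\cap R')R$.
The embedding dimension of $R'$ is smaller than that of $R$, so induction completes the proof.
\end{proof}

A vector field on the source restricts to a derivation $R\to S$.
The next lemma writes this derivation in terms of vector fields on the target, and it is the essential use of flatness.
For finite morphisms of projective varieties, the related device of reading a section of $f^*T_Y$ as a map $(f_*\mathcal O_X)^\vee\to T_Y$ appears in Hwang--Kebekus--Peternell \cite{HKP06}.

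\begin{lemma}\label{lem:base-change}
Let $(R,\fm)\to(S,\fn)$ be a flat local homomorphism of local algebras, and let $\fa$ be a marking of $R$.
Let $v:R\to S$ be a $\mathbb C$-derivation with $v(\fa_i)\subseteq\fa_iS$ for all $i$.
Then $v$ is a finite sum
\[
 v=\sum_\alpha s_\alpha\delta_\alpha,
 \qquad s_\alpha\in S,\quad\delta_\alpha\in\Der(R,\fa).
\]
\end{lemma}

\begin{proof}
Write $R=\mathbb C[[y_1,\ldots,y_N]]/(g_1,\ldots,g_p)$.
For each $i$, choose finitely many power series $h_{il}$ whose images generate $\fa_i$.
Consider the $R$-linear map
\[
\begin{aligned}
 \Phi:R^N&\longrightarrow R^p\oplus\bigoplus_{i,l}R/\fa_i,\\
 (u_j)_j&\longmapsto
 \Bigl(\Bigl(\sum_j\frac{\partial g_b}{\partial y_j}u_j\Bigr)_b,\
       \Bigl(\sum_j\frac{\partial h_{il}}{\partial y_j}u_j\Bigr)_{i,l}\Bigr).
\end{aligned}
\]
Evaluation on the $y_j$ identifies $\Der(R,\fa)$ with $\ker\Phi$.

Since $v(\fm^{e+1})\subseteq\fn^e$, the derivation $v$ is continuous and obeys the chain rule for power series.
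It is therefore determined by the vector $(v(y_j))_j\in S^N$.
By hypothesis this vector lies in the kernel of $\Phi\otimes_RS$.
Flatness gives $\ker(\Phi\otimes_RS)=(\ker\Phi)\otimes_RS$, which is the assertion.
\end{proof}

\section{Lifting linear parts}
\label{sec:lifting}

For a marked local algebra $(R,\fa)$, let $A(R,\fa)$ be the image of $\Aut(R,\fa)$ in $\GL(\fm/\fm^2)$.
We use the Levi decomposition in the following form: in characteristic zero, an extension of a reductive group by a unipotent group splits \cite{Mos56}.

The next lemma reduces the construction of an action to linear algebra.
It is the formal version of results in \cite{Mul86,HM89}.

\begin{lemma}\label{lem:levi}
The group $A=A(R,\fa)$ is algebraic and has the following properties.
\begin{enumerate}
\item If $\delta\in\Der(R,\fa)$ preserves $\fm$, then the endomorphism it induces on $\fm/\fm^2$ lies in $\Lie A$.
\item Every homomorphism from a reductive group to $A$ comes from an action on $(R,\fa)$.
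\item Every faithful action of a torus $H$ on $(R,\fa)$ extends to an action of a torus that maps isomorphically onto a maximal torus of $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $j\geq1$, let $B_j$ be the algebraic group of automorphisms of $R/\fm^{j+1}$ that preserve the images of the $\fa_i$.
Since ideals are closed, $\Aut(R,\fa)=\varprojlim B_j$.
The images of the maps $B_l\to B_j$ form a descending chain of closed subgroups, which stabilizes at a subgroup $A_j$.
The maps $A_{j+1}\to A_j$ are surjective, and $\Aut(R,\fa)=\varprojlim A_j$.
In particular $A=A_1$ is algebraic.
The kernel of $A_{j+1}\to A_j$ acts trivially on the graded pieces of $R/\fm^{j+2}$, so it is unipotent.

In (1), the derivation $\delta$ defines an element of $\Lie B_l$ for every $l$.
For large $l$, its image in $\Lie B_1$ lies in $\Lie A_1$.

In (2), let $G$ be the reductive group.
Given a homomorphism $G\to A_j$, the fiber product $G\times_{A_j}A_{j+1}$ is an extension of $G$ by a unipotent group.
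A splitting lifts the homomorphism to $A_{j+1}$.
The inverse limit of successive lifts is the required action.

In (3), choose a maximal torus $T_1\subseteq A_1$ containing the image of $H$.
Suppose that a torus $T_j\subseteq A_j$ containing the image of $H$ has been chosen.
Its preimage in $A_{j+1}$ is a connected solvable group.
Let $T_{j+1}$ be a maximal torus of this preimage that contains the image of $H$.
Then $T_{j+1}\to T_j$ is an isomorphism, and $\varprojlim T_j$ is the required torus.
\end{proof}

We can now transfer the group from $S$ to $R_0$, which is the step invoked at the start of the proof of the Descent Theorem.
The inclusion $R_0\to S$ is not claimed to be equivariant.

\begin{lemma}\label{lem:action}
In Setup~\ref{setup:standing}, let a connected reductive group $G$ act on $(S,\fa S)$.
Then $\fm_0S$ is $G$-stable, and there is an action of $G$ on $(R_0,\fa^0)$ for which \eqref{eq:graded} is equivariant.
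\end{lemma}

\begin{proof}
Each $v\in\Lie G$ acts on $S$ as a derivation that preserves the ideals $\fa_i^0S=\fa_iS$.
Apply Lemma~\ref{lem:base-change} to $R_0\to S$ to write
\begin{equation}\label{eq:expansion}
 v|_{R_0}=\sum_\alpha s_\alpha\delta_\alpha,
 \qquad s_\alpha\in S,\quad\delta_\alpha\in\Der(R_0,\fa^0).
\end{equation}
By the choice of $R_0$, every $\delta_\alpha$ preserves $\fm_0$.
Hence $v(\fm_0)\subseteq\fm_0S$, and the Leibniz rule gives $v(\fm_0S)\subseteq\fm_0S$.
As $G$ is connected, the image of $\fm_0S$ in every $S/\fn^L$ is $G$-stable.
So is $\fm_0S$, because it is closed.
By \eqref{eq:chain}, each $E_j$ is a rational representation of $G$.

We compute the action of $v$ on $E_1$.
Let $\overline s_\alpha\in\mathbb C$ be the residue of $s_\alpha$, and let $\overline\delta_\alpha$ be the endomorphism of $\fm_0/\fm_0^2$ induced by $\delta_\alpha$.
For $y\in\fm_0$, equation \eqref{eq:expansion} gives
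\[
 v(y)\equiv\sum_\alpha\overline s_\alpha\,\delta_\alpha(y)\pmod{\fn\fm_0S}.
\]
Under the isomorphism $\fm_0/\fm_0^2\simeq E_1$, the element $v$ therefore acts as $\sum_\alpha\overline s_\alpha\overline\delta_\alpha$.
This operator lies in $\Lie A(R_0,\fa^0)$ by Lemma~\ref{lem:levi}(1).
Since $G$ is connected, the representation $G\to\GL(E_1)$ takes values in $A(R_0,\fa^0)$.

By Lemma~\ref{lem:levi}(2), it comes from an action on $(R_0,\fa^0)$.
The algebra isomorphism \eqref{eq:graded} is then equivariant in degree one.
Both sides are generated in degree one, so it is equivariant in all degrees.
\end{proof}

\section{Zeros of invariant functions}
\label{sec:invariants}

The action given by Lemma~\ref{lem:action} may have a kernel.
The last ingredient of the Descent Theorem bounds this kernel by the dimension of the closed fiber of $R_0\to S$.

\begin{lemma}\label{lem:invariants}
Let $(S,\fn)$ be a local algebra that is a domain, and let a torus $T$ act on $S$ with finite kernel.
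If an ideal $\fb\subseteq\fn$ is generated by $T$-invariant elements, then $\dim S/\fb\geq\dim T$.
\end{lemma}

\begin{proof}
Put $r=\dim T$, and assume that $r>0$.
For a character $\chi$, let $S_\chi$ be the corresponding eigenspace.
The weight decompositions of the $S/\fn^j$ define a projection $S\to S_\chi$ that preserves each $\fn^j$ and commutes with multiplication by invariants.

A subtorus that acts trivially on $\fn/\fn^2$ acts trivially on $S$.
Hence there are nonzero eigenvectors $x_1,\ldots,x_r\in\fn$ with linearly independent weights $\chi_1,\ldots,\chi_r$.
Choose a discrete valuation $\nu$ of the fraction field whose ring dominates $S$, and put $C=\max_i\nu(x_i)$.
The $\fn$-adic order satisfies $\ord\leq\nu$.
Thus $\ord(x^\alpha)\leq C|\alpha|$ for $\alpha\in\mathbb N^r$.

Put $\chi=\sum_i\alpha_i\chi_i$.
Choose a nonzero $u_\alpha\in S_\chi$ of least order $e$; then $e\leq C|\alpha|$.
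The projection of an element of $\fb$ to $S_\chi$ is a sum of products of invariants in $\fn$ with elements of $S_\chi$.
It therefore lies in $\fn^{e+1}$.
Consequently $u_\alpha\notin\fb+\fn^{e+1}$.

The elements $u_\alpha$ with $|\alpha|\leq j$ thus have nonzero images in $S/(\fb+\fn^{Cj+1})$.
These images have distinct weights, so
\[
 \dim_{\mathbb C}S/(\fb+\fn^{Cj+1})\geq\binom{j+r}{r}.
\]
Hence the Hilbert--Samuel polynomial of $S/\fb$ has degree at least $r$.
\end{proof}

\begin{remark}\label{rem:toric}
Taking $\fb=0$ shows that complexity is nonnegative.
Now let $(R,\fa)$ be toric, with a torus $T$ of dimension $\dim R$ as in the definition.
By the lemma, $\fm$ contains no nonzero invariant.
Choose nonzero eigenvectors $y_1,\ldots,y_N$ generating $\fm$.
No nonconstant monomial in them is invariant, so their weights lie in an open half-space.
The subalgebra $\mathbb C[y_1,\ldots,y_N]$ is then positively graded with completion $R$.
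It is normal and has dimension $\dim T$, so it is the ring of an affine toric variety.
The $T$-stable ideals $\fa_i$ are generated by monomials.
If $R$ is regular, the $y_i$ may be taken to be formal coordinates.
\end{remark}

\section{Divisors, bundles and covers of projective space}
\label{sec:applications}

The only input from \cite{Xu26} is this statement: if a smooth complex analytic germ maps finitely onto a normal germ, then the latter is a quotient singularity.
It is needed only for Corollary~\ref{cor:divisors}, and only when $Y$ is singular.

\begin{proof}[Proof of Corollary~\ref{cor:divisors}]
The restriction of $f$ to a general $m$-plane through the origin is finite and surjective.
Hence $Y=\mathbb C^m/\Gamma$ as stated.
The quotient map is \'etale outside a subset of $Y$ of codimension at least two.
The fibers of $f$ near $0$ have dimension at most $n-m$, so the preimage of this subset also has codimension at least two.
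Its complement in a small ball is simply connected.
Thus $f$ lifts to $\mathbb C^m$ on that complement, and the lift extends to a germ $\widetilde f:(\mathbb C^n,0)\to(\mathbb C^m,0)$.
Its central fiber has dimension $n-m$, so $\widetilde f$ is flat \cite[Theorem~23.1]{Mat86}.

Let $h$ be a reduced equation for the preimage of $D$ in $\mathbb C^m$, and pass to completions.
A torus that preserves the radical of $(\widetilde f^*h)$ preserves each of its minimal primes, because a torus has no proper subgroup of finite index.
It therefore preserves $(\widetilde f^*h)$, which is a product of powers of these primes.
Apply the Descent Theorem with the marking $(h)$.
In the normal crossings case, Remark~\ref{rem:toric} shows that $(h)$ is generated by a monomial in formal coordinates.
\end{proof}

Modules are handled by square-zero extensions, which is one reason for allowing nonreduced rings in the Descent Theorem.

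\begin{proof}[Proof of Corollary~\ref{cor:bundles}]
Assume that $n\geq1$.
The forms defining $f$ give a finite flat homomorphism $P\to Q$ of polynomial rings in $n+1$ variables.
The graded $P$-module $M=\bigoplus_jH^0(\mathcal V(j))$ is finitely generated and reflexive.
By flatness, $M\otimes_PQ$ is reflexive.
It agrees with $\bigoplus_jH^0((f^*\mathcal V)(j))$ away from the origin, and hence everywhere.
It is therefore equivariant for a maximal torus of $\GL_{n+1}$.

Let $R$ and $S$ be the completions at the origin of the square-zero extensions $P\oplus M$ and $Q\oplus(M\otimes_PQ)$.
Mark $R$ by the ideal $\fa=\widehat M$.
Then $R\to S$ is flat and $c(S,\fa S)=0$, so $c(R,\fa)=0$.
Since maximal tori are conjugate, every maximal torus of $A(R,\fa)$ acts on the cotangent space of $\widehat P=R/\fa$ through a torus of dimension $n+1$.

By Lemma~\ref{lem:levi}(3), the action of $\Gm$ given by the grading extends to an action of such a maximal torus $T'$.
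As $T'$ commutes with the grading, it acts linearly on $P$ and compatibly on each graded piece of $M$.
Thus $\mathcal V$ is $T'$-equivariant, and $T'$ maps onto a maximal torus $T\subseteq\PGL_{n+1}$.
Decompose $\mathcal V$ into eigenbundles for $\ker(T'\to T)$.
Every character of this kernel extends to $T'$.
After the action on each eigenbundle is twisted by a suitable character, it factors through $T$.
\end{proof}

In Theorem~\ref{thm:projective}, the section ring of $X$ need not be flat over the polynomial ring.
The following lemma supplies enough linear functionals on it to imitate Lemma~\ref{lem:base-change}.
For smooth $X$ it is due to Lazarsfeld \cite{Laz80}, and the proof below is his regularity argument applied on a resolution.

\begin{lemma}\label{lem:functionals}
Let $f:X\to\mathbf P^n$ be finite and surjective, with $X$ a normal variety and $n\geq1$.
Let $s\in H^0(X,f^*\mathcal O(1))$.
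If $a(s)=0$ for every homomorphism $a:f_*\mathcal O_X\to\mathcal O(-1)$, then $s$ is the pull-back of a linear form.
\end{lemma}

\begin{proof}
Let $g:\widetilde X\to\mathbf P^n$ be the composite of $f$ with a projective resolution, and put $\mathcal E=g_*\omega_{\widetilde X}\otimes\omega_{\mathbf P^n}^{-1}$.
By duality for $f$, this is a subsheaf of full rank in $(f_*\mathcal O_X)^\vee$.
Pull-back and trace of $n$-forms give a splitting $\mathcal E=\mathcal O\oplus\mathcal E'$.
Here $\mathcal E'$ is a subsheaf of full rank in $(f_*\mathcal O_X/\mathcal O)^\vee$.

By Grauert--Riemenschneider vanishing,
\[
 H^i(\mathbf P^n,\mathcal E(-1-i))
 =H^i(\widetilde X,\omega_{\widetilde X}\otimes g^*\mathcal O(n-i)).
\]
For $0<i<n$, this group is zero by Kawamata--Viehweg vanishing.
For $i=n$ it is one-dimensional, and so comes entirely from the summand $\mathcal O$.
Thus $\mathcal E'(-1)$ is $0$-regular and hence globally generated.

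Its sections are homomorphisms $f_*\mathcal O_X/\mathcal O\to\mathcal O(-1)$, and they span the dual at the generic point.
The image of $s$ in the torsion-free sheaf $(f_*\mathcal O_X/\mathcal O)(1)$ is therefore zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:projective}]
Assume that $n\geq1$.
Let $P$ be the homogeneous coordinate ring of $\mathbf P^n$, and let $\fa_i\subseteq P$ be the saturated ideal of $V_i$.
Since $X$ is normal, $f^*\mathcal O(1)$ has a $T$-linearization.
Then $T'=T\times\Gm$ acts faithfully on
\[
 S=\bigoplus_{j\geq0}H^0(X,f^*\mathcal O(j))\supseteq P.
\]
Let $K$ be the space of constant vector fields on $\operatorname{Spec}P$ that preserve all the $\fa_i$.
Let $E\subseteq P_1$ be its annihilator.
By formula \eqref{eq:taylor}, which is now a finite sum, each $\fa_i$ is generated by $\fa_i\cap\Sym E$.

Fix $v\in\Lie T'$, regarded as a derivation of $S$ of degree zero.
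A homomorphism $a:f_*\mathcal O_X\to\mathcal O(e)$ induces a $P$-linear map $S\to P$ of degree $e$.
Thus $a\circ v|_P$ is a derivation of $P$ of degree $e$.
It preserves $\fa_i$, because $v$ preserves the sections of the twists of $\mathcal I_{V_i}\cdot\mathcal O_X$, and $a$ maps these sections into $\fa_i$.

For $e=-1$ this derivation lies in $K$, so $a(v(y))=0$ for every $y\in E$.
Lemma~\ref{lem:functionals} gives $v(E)\subseteq P_1$.
Next take $e=0$, with $a$ the trace divided by $\deg f$.
We obtain a linear vector field $\delta$ that preserves the $\fa_i$ and agrees with $v$ on $E$.
Since $[\delta,K]\subseteq K$, we have $\delta(E)\subseteq E$.
It follows that $T'$ preserves the subring $\Sym E\subseteq S$ and each ideal $\fa_i\cap\Sym E$.

Let $T_0$ be the identity component of the kernel of $T'\to\GL(E)$.
The field of $T_0$-invariant rational functions on $\operatorname{Spec}S$ has transcendence degree $n+1-\dim T_0$, and it contains $\Sym E$.
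Hence $\dim T_0\leq n+1-\dim E$.
Choose a complement to $E$ in $P_1$, and let a maximal torus of its general linear group act on it.
Together with the image of $T'$ in $\GL(E)$, this gives a torus in $\GL(P_1)$ that preserves every $\fa_i$.
Its dimension is
\[
 (\dim T+1-\dim T_0)+(n+1-\dim E)\geq\dim T+1.
\]
Its image in $\PGL_{n+1}$ contains the required torus.
\end{proof}

\begin{thebibliography}{HKP06}

\bibitem[Avr75]{Avr75}
L.~L. Avramov, \emph{Flat morphisms of complete intersections}, Soviet Math. Dokl. \textbf{16} (1975).

\bibitem[ER07]{ER07}
P.~Ebenfelt and L.~P. Rothschild, \emph{Images of real submanifolds under finite holomorphic mappings}, Comm. Anal. Geom. \textbf{15} (2007).

\bibitem[GR20]{GR20}
L.~Giraldo and R.~Roeder, \emph{Pulling back singularities of codimension one objects}, Proc. Amer. Math. Soc. \textbf{148} (2020); arXiv:1911.00628.

\bibitem[HM89]{HM89}
H.~Hauser and G.~M\"uller, \emph{Algebraic singularities have maximal reductive automorphism groups}, Nagoya Math. J. \textbf{113} (1989), 181--186.

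\bibitem[HKP06]{HKP06}
J.-M. Hwang, S.~Kebekus and T.~Peternell, \emph{Holomorphic maps onto varieties of non-negative Kodaira dimension}, J. Algebraic Geom. \textbf{15} (2006).

\bibitem[Laz80]{Laz80}
R.~Lazarsfeld, \emph{A Barth-type theorem for branched coverings of projective space}, Math. Ann. \textbf{249} (1980).

\bibitem[Laz84]{Laz84}
R.~Lazarsfeld, \emph{Some applications of the theory of positive vector bundles}, in: Complete intersections (Acireale, 1983), Lecture Notes in Math. \textbf{1092}, Springer, 1984.

\bibitem[Leb08]{Leb08}
J.~Lebl, \emph{Pullback of varieties by finite maps}, arXiv:0812.2498.

\bibitem[Loc26]{Loc26}
\emph{Local structure of finite morphisms from smooth varieties}, arXiv:2612.27890.

\bibitem[LM26]{LM26}
Y.~Luo and S.~Meng, \emph{Totally invariant subvarieties of $\mathbf P^n$}, arXiv:2610.10103.

\bibitem[Mat86]{Mat86}
H.~Matsumura, \emph{Commutative ring theory}, Cambridge University Press, 1986.

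\bibitem[MY26]{MY26}
Y.~Matsuzawa and S.~Yoshikawa, \emph{Totally invariant subsets of endomorphisms of projective space}, arXiv:2611.36041.

\bibitem[Mos56]{Mos56}
G.~D. Mostow, \emph{Fully reducible subgroups of algebraic groups}, Amer. J. Math. \textbf{78} (1956).

\bibitem[M\"ul86]{Mul86}
G.~M\"uller, \emph{Reduktive Automorphismengruppen analytischer $\mathbb C$-Algebren}, J. Reine Angew. Math. \textbf{364} (1986).

\bibitem[Now23]{Now23}
K.~J. Nowak, \emph{Pulling back singularities for analytic complete intersections}, arXiv:2307.05226.

\bibitem[OW02]{OW02}
G.~Occhetta and J.~A. Wi\'sniewski, \emph{On Euler--Jaczewski sequence and Remmert--Van de Ven problem for toric varieties}, Math. Z. \textbf{241} (2002).

\bibitem[Sai71]{Sai71}
K.~Saito, \emph{Quasihomogene isolierte Singularit\"aten von Hyperfl\"achen}, Invent. Math. \textbf{14} (1971).

\bibitem[SW73]{SW73}
G.~Scheja and H.~Wiebe, \emph{\"Uber Derivationen von lokalen analytischen Algebren}, Symposia Mathematica \textbf{11}, Academic Press, 1973.

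\bibitem[Xu26]{Xu26}
Z.~Xu, \emph{Finite covers and quotient singularities}, arXiv:2612.24504.

\end{thebibliography}

\end{document}
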